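\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\X}{\mathbf{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Lip}{\mathrm{Lip}}

\title[Quantum limits of generic hyperbolic surfaces]{Quantum limits of generic hyperbolic surfaces of large genus have almost maximal entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
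We prove that on almost every closed hyperbolic surface with large systole, all quantum limits have almost maximal entropy. The same holds with high probability for Weil--Petersson random surfaces of large genus. These surfaces therefore satisfy quantum unique ergodicity up to an error which tends to zero as the genus grows.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta$ be the non-negative Laplacian on a closed oriented hyperbolic surface $\X=\Gamma\backslash\HH$ of genus $g$. Denote by $\varphi_t$ the geodesic flow on the unit sphere bundle $S\X$ and by $\mu_L$ the Liouville probability measure. An $L^2$-normalized eigenfunction $\phi$, with $\Delta\phi=(\frac14+r^2)\phi$, has a \emph{Wigner distribution}
\[
W_\phi(u)=\langle \Op(u)\phi,\phi\rangle_{L^2(\X)},\qquad u\in C^\infty(S\X).
\]
The weak limits of Wigner distributions as $r\to\infty$ are $\varphi_t$-invariant probability measures. They do not depend on the quantization $\Op$ and are called \emph{quantum limits}. Anantharaman and Zelditch \cite{AZ07} showed that normalized Patterson--Sullivan distributions have the same limits, and Delarue and Palmirotta \cite{DP} extended the comparison of the two families to convex-cocompact surfaces. The problem behind these comparisons is to decide which invariant measures occur.

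By quantum ergodicity \cite{Sh74,Ze87,CdV85}, almost all members of an eigenbasis equidistribute. The quantum unique ergodicity (QUE) conjecture of Rudnick and Sarnak \cite{RS94} asserts that $\mu_L$ is the only quantum limit. The Kolmogorov--Sinai entropy $h(\mu)$ of an invariant measure lies in $[0,1]$, and it equals $1$ only for $\mu_L$. So QUE says that every quantum limit has entropy $1$.

Lindenstrauss \cite{Li06} proved the conjecture for Hecke eigenfunctions on compact arithmetic congruence surfaces. On a general surface, quantum limits have full support \cite{DJ18}, and after Anantharaman's proof of positive entropy \cite{An08}, Anantharaman and Nonnenmacher \cite{AN07} obtained $h(\mu)\geq\frac12$. The analogous bound is sharp for quantum cat maps \cite{FND03}. Cohen and Dyatlov have announced further work on the entropy, related to their nonlinear uncertainty principle \cite{CD26}, which gains a small inexplicit power. For surfaces of large genus, quantum ergodicity is known on average over a fixed spectral window \cite{LMS17,AS26}; this does not constrain the quantum limits of a given surface. To our knowledge, no entropy bound close to $1$ was known for any non-arithmetic hyperbolic surface.

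We obtain such a bound under the following condition, where $R\geq1$:
\begin{equation}\tag{$\mathrm H_R$}\label{eq:H}
\parbox{0.8\textwidth}{the systole of $\X$ is larger than $1/R$, and for each $q\in\HH$ the elements $\gamma\in\Gamma$ with $d(q,\gamma q)\leq R$ generate a cyclic (possibly trivial) group.}
\end{equation}
This is an open condition on the moduli space $\mathcal M_g$. It holds whenever the systole is larger than $R$.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. For all $g\geq2$ and $R\geq 1$, and for Lebesgue almost every $\X\in\mathcal M_g$ satisfying \eqref{eq:H}, every quantum limit $\mu$ of $\X$ satisfies
\[
h(\mu)\geq 1-CR^{-1/4}.
\]
\end{thm}

Put $\|u\|_{\Lip}=\sup|u|+\Lip(u)$. For random surfaces we deduce:

\begin{thm}\label{thm:WP}
There is an absolute constant $C$ such that a Weil--Petersson random surface $\X\in\mathcal M_g$ has the following properties with probability tending to $1$ as $g\to\infty$. Every quantum limit satisfies $h(\mu)\geq1-C(\log g)^{-1/4}$. For every sequence of normalized eigenfunctions $\phi_j$ with $r_j\to\infty$ and every $u\in C^\infty(S\X)$,
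\[
\limsup_{j\to\infty}\Big|W_{\phi_j}(u)-\int u\,d\mu_L\Big|\leq \frac{C\,\|u\|_{\Lip}}{\log\log g}.
\]
\end{thm}

\begin{rem}
\begin{enumerate}
\item In both theorems the surface is fixed while the frequency tends to infinity, and no eigenfunctions are discarded. By \cite{AZ07}, the conclusions also apply to the limits of normalized Patterson--Sullivan distributions.
\item Entropy is affine. Hence, in Theorem~\ref{thm:main}, a closed invariant set of topological entropy $h_0<1$ has mass at most $CR^{-1/4}/(1-h_0)$. The closed geodesics together carry mass at most $CR^{-1/4}$.
\item We do not prove QUE for any fixed genus, and the exceptional null set is not explicit. The time for which our method controls the wave flow is limited by the dimension of $\mathcal M_g$.
\end{enumerate}
\end{rem}

\subsection{Differences to the Ehrenfest time arguments}
The bound $\frac12$ comes from following the wave flow at frequency $T$ for times of order $\log T$. We follow it up to time $K\log T$ with $K$ large. The propagator is then a sum over about $T^{K}$ geodesics. We show that it has nearly square root cancellation on average over the moduli space. There are three steps.

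First, averaging removes all pairs of geodesics except those whose lengths have almost the same gradient on Teichm\"uller space. We count these pairs by cutting geodesics into blocks, as in \cite{BD17}. The count reduces to the norm of a matrix whose phase is the first variation of $\log|x-y|$.

Second, we bound this norm by induction on scales. Only $6g-6$ parameters are available, but under \eqref{eq:H} they imitate independent noise over a bounded range of scales, and they can be used again at every scale. Each step is a matrix concentration estimate in the manner of Rudelson \cite{Ru99}.

Third, we turn the long time estimate into an entropy bound by means of Bernstein's inequality. This resembles the polynomial method for quantum query complexity \cite{BBCMW}.

Long words of cutoffs were introduced into this problem in \cite{An08}. Random perturbations of the operator have been used to study eigenfunctions and propagation in \cite{ER17,IV}, generic roof functions to study transfer operators in \cite{Ts18}, and random alphabets to study fractal uncertainty in \cite{EH}. Here the operator is always the Laplacian of a metric of curvature $-1$, and the metric does not depend on the frequency.

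\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects facts on entropy and on deformations of $\Gamma$. Section~\ref{sec:lengths} counts pairs of geodesics with close length gradients. Section~\ref{sec:wigner} contains the long time estimate, Theorem~\ref{thm:precise}, from which we deduce Theorems~\ref{thm:main} and~\ref{thm:WP}.

\section{Preliminaries and background}\label{sec:prelim}

The letter $C$ denotes absolute constants unless stated otherwise. The constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on the surface, locally uniformly, and on all fixed parameters. They never depend on the large parameters $t$, $\ell$ and $T$. We fix a base point $o\in\HH$.

\subsection{Entropy and pressure}
For $a\in C(S\X)$ put
\[
P(a)=\sup_\nu\Big(h(\nu)+\int a\,d\nu\Big)-1,
\]
where $\nu$ ranges over invariant probability measures. For Lipschitz $a$ one has \cite{BR75}
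\[
P(a)=\lim_{t\to\infty}\frac1t\log Z_t(a),\qquad Z_t(a)=\int\exp\Big(\int_0^ta\circ\varphi_s\,ds\Big)d\mu_L .
\]
Entropy is upper semicontinuous, so by \cite[Thm.~9.12]{Wa82}
\begin{equation}\label{eq:dual}
h(\mu)-1=\inf_{a}\Big(P(a)-\int a\,d\mu\Big).
\end{equation}
To compare different metrics, we regard $a$ as a function on the bundle of directions of the underlying smooth surface. We write $\int_p^qa$ for the integral of $a$ along the oriented geodesic segment from $p$ to $q$. Moving $p$ and $q$ by at most $1$ changes it by at most $C\|a\|_{\Lip}$.

\begin{lem}\label{lem:count}
Let $a$ be smooth with $P(a)<\eta$ on $\X$, and fix $C_0>0$. On all surfaces close to $\X$, uniformly in $p\in\HH$, $t\geq 0$ and $s\in\R$,
\[
\#\Big\{\gamma\in\Gamma:\ |d(p,\gamma o)-t|\leq C_0,\ \int_p^{\gamma o}a\geq s\Big\}\lesssim e^{(1+\eta)t-s}.
\]
The same holds with the orientation of the segments reversed.
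\end{lem}

\begin{proof}
We may enlarge $C_0$. The unit vectors based near $p$ whose geodesic is near $\gamma o$ at time $t$ have measure $\asymp e^{-t}$. Therefore
\[
Z_t(a)\asymp e^{-t}\sum_{|d(p,\gamma o)-t|\leq C_0}\exp\int_p^{\gamma o}a .
\]
Cutting segments in two gives $Z_{t+t'}\leq C'Z_tZ_{t'}$ with a locally uniform constant $C'$. Since $P(a)<\eta$, we have $C'Z_{t_0}<e^{\eta t_0}$ for some $t_0$, and this persists on nearby surfaces. Hence $Z_t\lesssim e^{\eta t}$ on those surfaces, and the claim follows from Markov's inequality. Reversing the orientation does not change $Z_t$.
\end{proof}

\begin{lem}\label{lem:potential}
If $h(\mu)<1-\delta$, there is a smooth $a:S\X\to[0,1]$ with $\int a\,d\mu>\delta$ and $P(a)<\delta/8$. It can be taken from any fixed uniformly dense family of such functions.
\end{lem}

\begin{proof}
By \eqref{eq:dual} there is a continuous $f$ with $P(f)=0$ and $\int f\,d\mu>\delta$. Then $\int f\,d\nu\leq1-h(\nu)\leq 1$ for every invariant $\nu$. Let $f_n$ be the average of $f$ along the flow over $[0,2^n]$, and let $f_n^+$ be its positive part. Then $\max f_n\leq1+o(1)$.

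The functions $\nu\mapsto h(\nu)+\int f_n^+d\nu$ are upper semicontinuous and decrease with $n$. By ergodic decomposition their limit is at most $1$. By compactness, $P(f_n^+)<\delta/8$ for large $n$. Thus $\min(f_n^+,1)$ satisfies both inequalities for large $n$, and both are open conditions.
\end{proof}

We also need to know that large entropy forces equidistribution, uniformly in the surface.

\begin{prop}\label{prop:equi}
Suppose that the first non-zero eigenvalue satisfies $\lambda_1(\X)\geq c>0$. If $h(\mu)\geq1-\delta$ with $0<\delta<\frac12$, then
\[
\Big|\int f\,d\mu-\int f\,d\mu_L\Big|\leq\frac{C_c\,\|f\|_{\Lip}}{\log(1/\delta)},
\]
where $C_c$ depends only on $c$.
\end{prop}

\begin{proof}
In this proof $C$ may depend on $c$. We may assume that $\delta$ is small, $f$ is real, $\int f\,d\mu_L=0$ and $\|f\|_{\Lip}\leq1$. Put $t=1/\delta$. Normalize the area of $\X$ and the measure on each $S_p\X$ to be $1$, and let $\pi:S\X\to\X$ be the projection. For a weight $w$ define on $L^2(\X)$
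\[
\mathcal L[w]u(p)=\frac12\int_{t-1}^{t+1}\int_{S_p\X}w(\xi,s)\,u(\pi\varphi_s\xi)\,d\xi\,ds .
\]
Let $w_a(\xi,s)=\exp\int_0^sa(\varphi_{s'}\xi)\,ds'$ with $\|a\|_{\Lip}\leq1$. Then $\mathcal L[w_a]^n1(p)$ is an integral over broken geodesics $p,z_1,\dots,z_n$ in $\HH$, with density comparable to $e^{-t}$ at each step. Keep only those for which each $z_i$ lies within $\frac12$ of the point at distance $it$ on some ray from $p$. A given broken geodesic arises from a set of rays of measure at most $Ce^{-nt}$. This gives $Z_{nt}(a)\leq C^n\langle\mathcal L[w_a]^n1,1\rangle$, and hence
\begin{equation}\label{eq:PL}
tP(a)\leq\log\|\mathcal L[w_a]\|+C .
\end{equation}

Let $\Omega=\{\int_0^tf\circ\varphi_s\,ds>t^{3/4}\}$. Correlations decay exponentially, with constants depending only on $c$ \cite{Ra87}. So $\mu_L(\Omega)\leq Ct^{-1/2}$ by Chebyshev's inequality. The radial operator $\mathcal L[1]$ has norm at most $Ce^{-t/C}$ on functions of mean zero.

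Let $u,u'\geq0$ be unit vectors, and split each according to whether it exceeds $M=t^{1/6}$. The large parts have mean at most $1/M$. Hence
\[
\langle\mathcal L[1_\Omega]u,u'\rangle\leq M^2\mu_L(\Omega)+2/M+Ce^{-t/C}\leq Ct^{-1/6}.
\]
Take $a=\frac{\log t}{6t}f$. Then $w_a\leq C(1+t^{1/6}1_\Omega)$, so $tP(a)\leq C$ by \eqref{eq:PL}. By \eqref{eq:dual}, $\int a\,d\mu\leq\delta+P(a)\leq C/t$. Thus $\int f\,d\mu\leq C/\log t$. The same applies to $-f$.
\end{proof}

\subsection{Deformations and boundary vector fields}
Let $G=\mathrm{PSL}(2,\R)$. We view its Lie algebra $\g$ as the space of Killing fields on $\HH\cup\partial_\infty\HH$. Near the inclusion, $\mathrm{Hom}(\Gamma,G)$ is a manifold of dimension $D=6g-3$ consisting of cocompact Fuchsian representations. Its tangent space is the space of cocycles $Z^1(\Gamma,\g)$, and it maps submersively to Teichm\"uller space \cite{Go84}. It therefore suffices to prove almost everywhere statements on $\mathrm{Hom}(\Gamma,G)$.

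Parametrize these representations as $\varrho_b$, with $b$ in a small ball $\mathbb B\subset\R^D$. Choose diffeomorphisms $F_b$ of $\HH$, smooth in $b$, with $F_b\circ\gamma=\varrho_b(\gamma)\circ F_b$. Pulling back by $F_b$ gives $\Gamma$-invariant hyperbolic metrics $\mathsf g_b$, with distances $d_b$, on one fixed manifold. For $v\in\R^D$, the symbol $\partial_v$ denotes the derivative in $b$ in the direction $v$.

Fix $b$ and use $F_b$ to identify $\Gamma$ with $\varrho_b(\Gamma)$. The vector field $Y_v=(\partial_vF_b)\circ F_b^{-1}$ satisfies $Y_v-\gamma_*Y_v=c_v(\gamma)$, where $v\mapsto c_v$ is an isomorphism onto $Z^1(\Gamma,\g)$. The Lie derivative of the metric along $Y_v$ is the $\Gamma$-invariant tensor $\partial_v\mathsf g_b$.

For a vector field $V$ on $\partial_\infty\HH$, let $\|V\|_p$ and $\|V\|_{3,p}$ be its $C^0$ and $C^3$ norms in the visual angle at $p$. Note that $\|V\|_p\leq e^{d(p,q)}\|V\|_q$. Put
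\[
\mathcal V=\{V\text{ continuous}:\ V-\gamma_*V\in\g\text{ for all }\gamma\in\Gamma\}.
\]

\begin{lem}\label{lem:boundary}
The field $Y_v$ has a continuous boundary value $V_v$. The map $v\mapsto V_v$ is an isomorphism $\R^D\to\mathcal V$, and $\|V_v\|_o\asymp|v|$. Subtract from $Y_v$ a Killing field, linear in $v$, so that the result $Y$ vanishes at $o$. In polar coordinates $(s,\theta)$ at $o$, the boundary value $V$ of $Y$ then satisfies
\begin{equation}\label{eq:angular}
Y^\theta(s,\theta)=V(\theta)+O(e^{-s}|v|),\qquad s\geq1 .
\end{equation}
\end{lem}

\begin{proof}
The tensor $\dot{\mathsf g}=\partial_v\mathsf g_b$ and its covariant derivative are $O(|v|)$. We have
\[
\dot{\mathsf g}_{ss}=2\partial_sY^s,\qquad \dot{\mathsf g}_{s\theta}=\partial_\theta Y^s+\sinh^2(s)\,\partial_sY^\theta .
\]
The first equation gives $Y^s=O(s|v|)$ and $\partial_\theta Y^s=O(e^s|v|)$. The second then gives $\partial_sY^\theta=O(e^{-s}|v|)$. This proves \eqref{eq:angular}, the continuous extension, and $\|V_v\|_o\lesssim|v|$.

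Clearly $V_v-\gamma_*V_v=c_v(\gamma)$, which gives $|v|\lesssim\|V_v\|_o$. Any $V\in\mathcal V$ defines a cocycle, so $V-V_v$ is $\Gamma$-invariant for some $v$. An invariant continuous field vanishes at the fixed points of all hyperbolic elements of $\Gamma$. These are dense, so $V=V_v$.
\end{proof}

Under \eqref{eq:H}, every smooth vector field on the circle can be imitated by an element of $\mathcal V$.

\begin{lem}\label{lem:poincare}
Assume \eqref{eq:H} with $R\geq2$. Let $q\in\HH$ and let $B$ be a $C^3$ vector field on $\partial_\infty\HH$. There is $\widehat B\in\mathcal V$ with $\|\widehat B\|_o\leq CR\|B\|_{3,q}$ such that for every $p\in\HH$
\begin{equation}\label{eq:poincare}
\widehat B=\sum_{d(\gamma q,p)\leq R/2}\gamma_*B+K_p+E_p,
\end{equation}
where $K_p\in\g$ and
\[
\|E_p\|_p\leq CR^2e^{-R/2}\|B\|_{3,q},\qquad \|K_p\|_o\lesssim e^{2d(o,p)}\|B\|_{3,q}.
\]
\end{lem}

\begin{proof}
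Normalize $\|B\|_{3,q}=1$. Let $d=d(p,q)$ and let $x_*$ be the endpoint of the ray from $q$ through $p$. Let $K\in\g$ have the same $2$-jet as $B$ at $x_*$. Seen from $q$, the field $B-K$ has length at most $C\angle_q(x,x_*)^3$ at $x$. The ratio of the visual metrics at $p$ and $q$ is at most $Ce^{-d}\angle_q(x,x_*)^{-2}$. Moreover
\[
\tan\tfrac12\angle_q(x,x_*)=e^{-d}\cot\tfrac12\angle_p(x,q).
\]
So, seen from $p$, the length of $B-K$ at $x$ is at most
\begin{equation}\label{eq:jet}
\frac{Ce^{-2d}}{\angle_p(x,q)+e^{-d}} .
\end{equation}
Apply this to $\gamma_*B$ and $\gamma q$ to get Killing fields $K_{\gamma,p}$.

By \eqref{eq:H}, a unit ball contains at most $CR$ points of $\Gamma q$. Hence at most $CR2^j$ of the points with $n\leq d(p,\gamma q)<n+1$ lie within angle $2^je^{-n}$ of $x$. The sum of \eqref{eq:jet} over this shell is therefore at most $CR(n+1)e^{-n}$. It follows that the series
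\[
\Sigma_p=\sum_{\gamma\in\Gamma}(\gamma_*B-K_{\gamma,p})
\]
converges absolutely and uniformly. The terms with $d(p,\gamma q)>R/2$ contribute at most $CR^2e^{-R/2}$ to $\|\Sigma_p\|_p$.

The difference $\Sigma_p-\Sigma_{p'}$ is a convergent sum of Killing fields, so it lies in $\g$. The same applies to $\gamma_*\Sigma_p-\Sigma_{\gamma p}$. Thus $\widehat B=\Sigma_o$ lies in $\mathcal V$ and satisfies \eqref{eq:poincare}. Finally, \eqref{eq:poincare} gives $\|K_p\|_p\lesssim e^{d(o,p)}$, and the bound on $\|K_p\|_o$ follows.
\end{proof}

\section{Variation of lengths}\label{sec:lengths}

For distinct $x,y\in\partial_\infty\HH$, let $\Phi_v(x,y)$ be the derivative of $2\log|x-y|$ when both points move along $V_v$. Here $|x-y|$ is the chordal distance seen from $o$. In any real M\"obius coordinate,
\begin{equation}\label{eq:phase}
\Phi_v(x,y)=2\,\frac{V_v(x)-V_v(y)}{x-y}
\end{equation}
up to a \emph{separable} term, that is, a function of $x$ plus a function of $y$. Adding a Killing field to $V_v$ also changes \eqref{eq:phase} by a separable term.

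Let $\omega_\ell$ be the probability measure on $\R^D$ with density proportional to $\exp(-e^{-\ell}|v|)$. Its Fourier transform is positive:
\begin{equation}\label{eq:FT}
\int e^{iv\cdot Z}\,d\omega_\ell(v)=(1+e^{2\ell}|Z|^2)^{-(D+1)/2}.
\end{equation}
Throughout this section $\X$ satisfies \eqref{eq:H}, and $R$ exceeds a large absolute constant.

\subsection{An uncertainty principle for rough phases}

\begin{prop}\label{prop:FUP}
Let $k\geq2$ be even and let $I_0,J_0$ be disjoint closed arcs. Let $\mathcal A$ and $\mathcal B$ be finite families of points of $I_0$ and $J_0$, with repetitions allowed. Put $M_v=(e^{i\Phi_v(x,y)})_{x\in\mathcal A,\,y\in\mathcal B}$ and
\[
\Theta=\max\big\{\#(\mathcal A\cap I)\,\#(\mathcal B\cap J):\ I,J\text{ arcs},\ |I|,|J|\leq1,\ |I||J|=e^{-\ell}\big\}.
\]
Then, uniformly in $\mathcal A$ and $\mathcal B$,
\[
\int\|M_v\|^{2k}\,d\omega_\ell(v)\lesssim e^{14\ell}\big(e^{\eps\ell}\Theta\big)^k,\qquad \eps=\frac{C\log(Rk)}{R}.
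\]
\end{prop}

We write $\|\cdot\|_k$ for Schatten norms and use two facts about them. The first is the matrix Rosenthal inequality \cite[Cor.~7.4]{MJCFT}: for independent positive semidefinite random matrices $P_j$ and even $k$,
\begin{equation}\label{eq:rosenthal}
\E\Big\|\sum_jP_j\Big\|_k^k\leq(Ck)^k\Big(\Big\|\sum_j\E P_j\Big\|_k^k+\sum_j\E\|P_j\|_k^k\Big).
\end{equation}
The second concerns functions $F(x,y)$ on a product of intervals $I\times J$, with left endpoints $x_0,y_0$. Call $F$ \emph{harmless} if it is a sum of at most $C$ real terms of the following kinds:
\begin{itemize}
\item a separable term;
\item a product $u(x)w(y)$ with $|u|,|w|\leq C$;
\item a function which, for each $y$, is holomorphic and bounded by $C$ on the disc $|x-x_0|\leq2|I|$, or the same with the two variables exchanged.
\end{itemize}
If $F$ is harmless, then entrywise multiplication by $e^{iF}$ has norm at most $C$ on every Schatten class. Indeed, Taylor expansion writes $e^{iF}=\sum_nu_n(x)w_n(y)$ with $\sum_n\sup|u_n|\sup|w_n|\leq C$.

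\begin{proof}[Proof of Proposition~\ref{prop:FUP}]
\emph{Step 1: a larger family of phases.} Put $\Lambda=\lfloor e^{R/10}\rfloor$. After cutting the arcs into $O(1)$ pieces, we can work in a coordinate of the upper half-plane in which $I_0\subset[-2,-1]$, $J_0\subset[1,2]$ and $|I_0|,|J_0|\leq1/\Lambda$. For $K\in\g$ let $M(v,K)$ be the matrix with phase
\[
2\,\frac{V_v(x)+K(x)-V_v(y)}{x-y}.
\]
Let $\omega$ be the probability measure on $\R^D\times\g$ with density proportional to $\exp(-e^{-\ell}|v|-e^{-4\ell}\|K\|_o)$. For intervals $I\subset I_0$ and $J\subset J_0$, let $M_{I,J}$ be the corresponding submatrix, and put
\[
Q(I,J)=\int\|M_{I,J}(v,K)\|_{2k}^{2k}\,d\omega .
\]
For $K$ in a small fixed ball, $2K(x)/(x-y)$ is harmless. This ball has measure $\asymp e^{-12\ell}$. Hence the integral in the proposition is $\lesssim e^{12\ell}Q(I_0,J_0)$.

Cut $I$ and $J$ into $\Lambda$ equal half-open intervals $I_n$ and $J_j$, numbered from left to right by $0,\dots,\Lambda-1$. We claim that
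\begin{equation}\label{eq:recursion}
Q(I,J)\leq(CR^4k)^k\Big(\sum_nQ(I_n,J)+\sum_jQ(I,J_j)\Big)
\end{equation}
whenever $|I||J|\geq C_*e^{-\ell}$. Here $C_*$ is a large constant which may depend on the surface and on $R$.

The claim implies the proposition. After at most $\ell/\log\Lambda$ iterations we reach at most $e^{2\ell}$ boxes with $|I||J|<C_*e^{-\ell}$. For these, the Hilbert--Schmidt norm gives $Q(I,J)\lesssim\Theta^k$. The accumulated constant is at most $(CR^4k)^{k\ell/\log\Lambda}\leq e^{k\eps\ell}$.

\emph{Step 2: colouring.} Put $p=x_0+i|I|$ and $q=y_0+i|J|$. Let $H$ be the cyclic group generated by the elements of $\Gamma$ that move $q$ by at most $R$. Let $\widetilde J_j$ be the closed interval concentric with $J_j$ and twice as long. We split the indices $j$ into at most $CR^2$ classes. Each class $\mathcal C$ is a singleton, or satisfies
\begin{equation}\label{eq:disjoint}
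\text{the sets }h\widetilde J_j\ \ (h\in H,\ j\in\mathcal C)\text{ are pairwise disjoint.}
\end{equation}
If $H$ is trivial, take residue classes modulo $3$. Otherwise let $f_1,f_2$ be its fixed points, and put $\tau(y)=\log|(y-f_1)/(y-f_2)|$, omitting a factor if its fixed point is $\infty$. The generator of $H$ translates $\tau$ by more than $1/R$, and $|\tau'(y)|\leq2/\mathrm{dist}(y,\{f_1,f_2\})$.

Make singletons of the at most $CR$ indices for which $\widetilde J_j$ is within $5R|J|/\Lambda$ of a fixed point. Each remaining interval has $\tau$-length less than $1/R$. Their union lies in three intervals of total $\tau$-length at most $C\log\Lambda$, so it meets each $H$-orbit in at most $CR^2$ points. Thus their images in the quotient by $H$, which consists of two circles, are arcs covering each point at most $CR^2$ times. Arcs on a circle with multiplicity at most $n$ can be split into $2n$ families of disjoint arcs. This gives the classes.

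\emph{Step 3: separating rows from columns.} Fix a class $\mathcal C$ satisfying \eqref{eq:disjoint}, and consider only the columns $y\in J_j$ with $j\in\mathcal C$. Give such a column the label $j$. The elements $\gamma$ with $d(\gamma q,p)\leq R/2$ lie in a single coset of $H$. So a row $x$ belongs to $\gamma\widetilde J_j$, for such a $\gamma$, for at most one $j\in\mathcal C$. Give the row this label, or the label $*$ if there is none.

The entries with equal row and column labels form a block diagonal matrix. Its Schatten norm to the power $2k$ is at most $\sum_j\|M_{I,J_j}\|_{2k}^{2k}$. The remaining entries form the matrix $4\,\E_SM^S$. Here $S$ is a uniformly random subset of $\mathcal C\cup\{*\}$, and $M^S$ keeps the rows with label outside $S$ and the columns with label in $S$. By the triangle inequality, \eqref{eq:recursion} follows if we prove, for each fixed $S$,
\begin{equation}\label{eq:MS}
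\int\|M^S\|_{2k}^{2k}\,d\omega\leq(Ck)^k\Big(\sum_nQ(I_n,J)+\sum_jQ(I,J_j)\Big).
\end{equation}

\emph{Step 4: a random deformation.} For $j\in S\cap\mathcal C$, let $\theta_j$ be independent and uniform in $\{0,\dots,\Lambda-1\}$. Let $B_j$ be a standard bump field supported in $\widetilde J_j$ and equal to $\partial_y$ on $J_j$. Put
\[
B=\sum_{j\in S\cap\mathcal C}\alpha_jB_j,\qquad \alpha_j=\frac{\pi(x_0-y_0)^2\,\theta_j}{|I|}.
\]
Then $\|B\|_{3,q}\leq C\Lambda^4/(|I||J|)$. Apply Lemma~\ref{lem:poincare}, write $\widehat B=V_{v'}$, and put $K'=K_q-K_p$. We have $d(o,p),d(o,q)\leq\ell+O(1)$. So, for $C_*$ and $\ell$ large, $|v'|\leq e^{\ell}$ and $\|K'\|_o\leq e^{4\ell}$. Translation by $(v',K')$ thus changes the density of $\omega$ by a factor of at most $e^2$, and
\begin{equation}\label{eq:shift}
\int\|M^S(v,K)\|_{2k}^{2k}\,d\omega\leq e^2\int\E_\theta\|M^S(v+v',K+K')\|_{2k}^{2k}\,d\omega .
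\end{equation}

We compute the change of phase. Let $x$ be a row of $M^S$ and $y\in J_j$ a column. The sum in \eqref{eq:poincare} for the point $p$ vanishes at $x$, because the label of $x$ is not in $S$. The sum for the point $q$ equals $\alpha_j$ at $y$, by \eqref{eq:disjoint}. The phase therefore changes by
\[
2\,\frac{K_q(x)-K_q(y)}{x-y}+\frac{2E_p(x)}{x-y}-\frac{2E_q(y)}{x-y}-\frac{2\alpha_j}{x-y}.
\]
The first term is separable. By the choice of $\Lambda$, both $\|E_p\|_p$ and $\|E_q\|_q$ are at most $C/(|I||J|)$. Hence $|E_p|\leq C/|J|$ on $I$ and $|E_q|\leq C/|I|$ on $J$. Subtracting the value at $y=y_0$ from the second term, and the value at $x=x_0$ from the third, shows that both are harmless. Up to a function of $y$, the last term equals
\[
\frac{2\alpha_j(x-x_0)}{(x-y)(x_0-y)}=2\pi\theta_j\frac{x-x_0}{|I|}+F(x,y).
\]
Here $F$ is holomorphic in $x$ and bounded by $C\Lambda(|I|+|J|)\leq C$, so it is harmless. For $x\in I_n$, we may also replace $(x-x_0)/|I|$ by $n/\Lambda$, at the cost of a product of bounded functions.

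Let $N_j$ be the part of $M^S(v,K)$ with columns in $J_j$. Let $D_j$ multiply the rows in $I_n$ by $e^{2\pi i\theta_jn/\Lambda}$. We have shown that
\[
\|M^S(v+v',K+K')\|_{2k}^{2k}\leq C^k\Big\|\sum_jD_jN_j\Big\|_{2k}^{2k}=C^k\Big\|\sum_jD_jN_jN_j^*D_j^*\Big\|_k^k .
\]
The summands on the right are independent and positive semidefinite. The sum of their expectations is exactly
\[
\sum_n1_{I_n}M^S(v,K)M^S(v,K)^*1_{I_n}.
\]
Passing to a submatrix does not increase Schatten norms. So \eqref{eq:rosenthal} and \eqref{eq:shift} give \eqref{eq:MS}.
\end{proof}

\subsection{Geodesics with close length gradients}
Fix $p,p'\in\HH$ at bounded distance from $o$, and fix $m\geq2$. Put $o_0=p$, $o_m=p'$, and $o_i=o$ for $0<i<m$. A sequence $\gamma_1,\dots,\gamma_m\in\Gamma$ defines a broken geodesic with vertices $p_i=\gamma_1\cdots\gamma_io_i$, where $p_0=p$. Its $i$-th \emph{block} is a translate of the segment from $o_{i-1}$ to $\gamma_io_i$. For $0<i<m$, let $x_i$ and $y_i$ be the directions from $o$ to $\gamma_i^{-1}o_{i-1}$ and to $\gamma_{i+1}o_{i+1}$.

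The next lemma is a differentiated form of the avalanche principle of \cite{GS01}.

\begin{lem}\label{lem:broken}
Suppose that all blocks have length $\ell+O(1)$ and that $|x_i-y_i|\gtrsim1$ for all $i$. Then
\begin{equation}\label{eq:broken}
\partial_vd_b(p_0,p_m)=\sum_{i=1}^ms_i(\gamma_i,v)+\sum_{i=1}^{m-1}\Phi_v(x_i,y_i)+O(\ell e^{-\ell}|v|),
\end{equation}
where $s_i(\gamma_i,v)$ is linear in $v$ and does not depend on the other blocks.
\end{lem}

\begin{proof}
Let $\ell_i$ be the block lengths and $\vartheta_i$ the angles at the interior vertices. Then $2\cosh d(p_0,p_m)$ is the squared Hilbert--Schmidt norm of a product of diagonal matrices and rotations. Expanding this product gives
\[
d(p_0,p_m)=\sum_i\ell_i+2\sum_i\log\sin(\vartheta_i/2)+E .
\]
Here $E$ is a smooth function of the variables $e^{-\ell_i}$ and $\vartheta_i$, which vanishes when all $e^{-\ell_i}$ vanish. We have $\partial_v\ell_i=O(\ell|v|)$.

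To differentiate $\vartheta_i$, translate the vertex to $o$ and subtract a Killing field so that $o$ does not move. By \eqref{eq:angular}, the directions $x_i$ and $y_i$ then move along $V_v$ minus that Killing field, up to $O(e^{-\ell}|v|)$. Since $2\sin(\vartheta_i/2)=|x_i-y_i|$, the derivative of $2\log\sin(\vartheta_i/2)$ is $\Phi_v(x_i,y_i)+O(e^{-\ell}|v|)$ plus a separable term. We absorb the separable term in $s_i$ and $s_{i+1}$. Finally, $\partial_v\vartheta_i=O(|v|)$, so $\partial_vE=O(\ell e^{-\ell}|v|)$.
\end{proof}

Now fix $\delta>0$, a smooth $a:S\X\to[0,1]$ with $P(a)<\delta/8$, an integer $N\geq1$, a set $\mathcal S\subset\{1,\dots,N\}$ and a constant $C_1$.

\begin{definition}\label{def:adm}
An element $\gamma\in\Gamma$ is \emph{admissible} if $|d(p,\gamma p')-2N\ell|\leq C_1$ and the following holds for each $i\in\mathcal S$. Along the ray from $p$ through $\gamma p'$, the function $a$ has average at least $\delta/3$ over both the first and the last quarter of the time interval $[2(i-1)\ell,2i\ell]$.
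\end{definition}

\begin{prop}\label{prop:collisions}
The number of pairs $(\gamma,\gamma')$ of admissible elements with
\begin{equation}\label{eq:collision}
\big|\nabla_b\,d_b(p,\gamma p')-\nabla_b\,d_b(p,\gamma'p')\big|\leq3e^{-\ell}
\end{equation}
is
\[
\lesssim\exp\Big(\ell\big(2N+16+2N\eps-\tfrac{\delta}{10}\#\mathcal S\big)\Big),\qquad \eps=\frac{C\log(RN)}{R}.
\]
\end{prop}

\begin{proof}
Put $m=2N$. For each admissible $\gamma$, choose points of $\Gamma o$ near the points at distances $\ell,2\ell,\dots,(m-1)\ell$ on the segment from $p$ to $\gamma p'$. This writes $\gamma=\gamma_1\cdots\gamma_m$ as in Lemma~\ref{lem:broken}. Moreover $\gamma_i\in\mathcal G_i$, where the sets $\mathcal G_i$ are defined by the following conditions. Every block has length $\ell+O(1)$. For $i\in\mathcal S$, the integral of $a$ is at least $\delta\ell/6-O(1)$ over the first half of block $2i-1$, and over the second half of block $2i$.

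Cover the set of pairs $(x_i,y_i)$ that occur by finitely many products of disjoint closed arcs. Let $\sigma$ be the sum of the indicator functions of these products. Write the two sums in \eqref{eq:broken} together as $v\cdot Z(\gamma_1,\dots,\gamma_m)$. If \eqref{eq:collision} holds, the two vectors $Z$ differ by $O(\ell e^{-\ell})$. By \eqref{eq:FT}, the number of such pairs is therefore
\[
\lesssim\ell^{D+1}\int\Big|\sum_{\gamma_1\in\mathcal G_1,\dots,\gamma_m\in\mathcal G_m}e^{iv\cdot Z(\gamma_1,\dots,\gamma_m)}\prod_{i=1}^{m-1}\sigma(x_i,y_i)\Big|^2d\omega_\ell(v).
\]
Let $M_i(v)$ be the matrix on $\mathcal G_i\times\mathcal G_{i+1}$ with entries $\sigma(x_i,y_i)e^{i\Phi_v(x_i,y_i)}$. The terms $s_i$ act as diagonal unitary matrices, and $\#\mathcal G_i\lesssim e^\ell$. So the integrand is $\lesssim e^{2\ell}\prod_i\|M_i(v)\|^2$. By H\"older's inequality and Proposition~\ref{prop:FUP} with $k=m$, the number of pairs is
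\begin{equation}\label{eq:product}
\lesssim\ell^{D+1}e^{16\ell}\prod_{i=1}^{m-1}e^{\eps\ell}\Theta_i ,
\end{equation}
where $\Theta_i$ is the quantity $\Theta$ for the rows and columns of $M_i$.

An arc $I$ with $|I|\geq e^{-\ell}$ contains $\lesssim|I|e^\ell$ directions of orbit points at distance $\ell+O(1)$. Hence $\Theta_i\lesssim e^\ell$ for all $i$.

Now let $i\in\mathcal S$ and consider $M_{2i-1}$. Seen from the common vertex, the constraints on blocks $2i-1$ and $2i$ both concern their outer halves. The rays through an arc of length $e^{-\ell/2}$ pass within bounded distance of a common point at distance $\ell/2$. By Lemma~\ref{lem:count}, such an arc contains
\[
\lesssim e^{(1+\delta/8-\delta/3)\ell/2}\leq e^{\ell/2-\delta\ell/10}
\]
rows, and the same holds for columns. If $|I||J|=e^{-\ell}$, then one of the two arcs has length at least $e^{-\ell/2}$. Therefore $\Theta_{2i-1}\lesssim e^{\ell-\delta\ell/10}$. Substituting in \eqref{eq:product} proves the proposition.
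\end{proof}

\section{Wigner distributions beyond the Ehrenfest time}\label{sec:wigner}

\subsection{Quantization and propagators}
Let $\Op_T$ be a semiclassical quantization with parameter $1/T$, with kernels supported near the diagonal. We extend functions $\chi$ on $S\X$ to the cotangent bundle by homogeneity and a cutoff. We use three standard facts \cite[Chs.~3--5, 13, 14]{Zw12}. In them, $k_0$ is an absolute constant and $\|\chi\|=\|\chi\|_{C^{k_0}}$.
\begin{enumerate}
\item[(Q1)] If $0\leq\chi\leq1$, then $\Op_T(\chi)$ is within $O(T^{-1/2}\|\chi\|)$ in norm of a self-adjoint operator $A$ with $0\leq A\leq1$.
\item[(Q2)] On $\HH$, let $\psi=-d(\cdot,q)$ and let $u$ be supported in $\{d(\cdot,q)\geq2\}$. Then
\[
\Op_T(\chi)(e^{iT\psi}u)=e^{iT\psi}\chi(\nabla\psi)u+O(T^{-1}\|\chi\|\|u\|_{C^{k_0}})
\]
pointwise, and the error is supported within distance $1$ of the support of $u$.
\item[(Q3)] If $\phi$ is a normalized eigenfunction with $|r-T|\leq1$, there is a probability measure $\nu$ on $S\X$ (a Husimi measure) such that for all $\chi$
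\[
|\langle\Op_T(\chi)\phi,\phi\rangle-\nu(\chi)|+\big|\nu\big(\partial_t|_{t=0}\,\chi\circ\varphi_t\big)\big|\lesssim T^{-1/2}\|\chi\| .
\]
\end{enumerate}

Let $0<\beta\leq\beta_0$, where $\beta_0$ is a small absolute constant, and put
\[
\ell=\beta\log T,\qquad L=2\ell .
\]
Given $a$ and $\delta$, let $A_-$ and $A_+$ be the averages of $a\circ\varphi_t$ over the first and the last quarter of $[0,L]$. Fix a smooth $\kappa:\R\to[0,1]$ which vanishes below $2\delta/5$ and equals $1$ above $\delta/2$. Put
\[
\chi=\kappa(A_-)\,\kappa(A_+).
\]
Since the curvature is $-1$, we have $\|\chi\|_{C^j}\lesssim e^{jL}$ for each $j$.

Fix $\psi_0\in C_c^\infty((-1,1))$ with $\psi_0\geq0$ and integral $1$. Put
\[
\mathsf k(s)=\frac{e^{i\pi/4}}{\sqrt{2\pi}}\,T^{1/2}e^{-iTs}(\sinh s)^{-1/2}\psi_0(s-L).
\]
Let $\xi(z,z')$ be the unit vector at $z$ pointing to $z'$. For a function $\chi'$ on $S\X$, define an operator on $L^2(\X)$ by
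\[
U_{\chi'}u(z)=\int_{\HH}\mathsf k(d(z,z'))\,\chi'(\xi(z,z'))\,u(z')\,dz'.
\]
We use only $\chi'=1$ and $\chi'=\chi$.

\begin{lem}\label{lem:onestep}
As $T\to\infty$, we have $\|U_1\|\leq1+o(1)$ and $\|U_\chi-\Op_T(\chi)U_1\|=o(1)$. An eigenfunction with $|r-T|\leq1/T$ is an eigenvector of $U_1$ and of $U_1^*$, with eigenvalues $1+o(1)$.
\end{lem}

\begin{proof}
The operator $U_1$ is radial. It multiplies an eigenfunction with parameter $r$ by
\[
\mathsf h(r)=2\pi\int\mathsf k(s)(\sinh s)^{1/2}u_r(s)\,ds,\qquad u_r(s)=(\sinh s)^{1/2}P_{-1/2+ir}(\cosh s).
\]
For large real $r$ we have $u_r(s)=(2/\pi r)^{1/2}(\cos(rs-\pi/4)+O(1/r))$, uniformly in $s\geq1$. So for $|r-T|\leq T^{1/2}$,
\[
\mathsf h(r)=\int e^{i(r-T)s}\psi_0(s-L)\,ds+o(1).
\]
For the rest of the spectrum, use $|u_r(s)|\leq e^{s/2}$ and the equation $u_r''+(r^2+\frac14\sinh^{-2}s)u_r=0$. Each integration by parts with this equation gains a factor $O(T/|r^2-T^2|)=O(T^{-1/2})$, so $\mathsf h(r)=O(T^{-\infty})$ there. This proves the claims on $U_1$.

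By (Q2), the kernel of $U_\chi-\Op_T(\chi)U_1$ on $\HH$ is $O(T^{-1/2}e^{(k_0-1/2)L})$. It is supported where $d(z,z')\leq L+2$. By Schur's test its norm is $O(T^{-1/2}e^{(k_0+1/2)L})$, which tends to zero if $\beta_0$ is small.
\end{proof}

\subsection{The long time estimate}
For $\mathcal S\subset\{1,\dots,N\}$ put
\[
U_{\mathcal S}=U_{\chi_1}\cdots U_{\chi_N},\qquad \chi_i=\begin{cases}\chi,&i\in\mathcal S,\\1,&i\notin\mathcal S.\end{cases}
\]
This operator propagates for the time $2N\beta\log T$.

\begin{thm}\label{thm:precise}
Let $\X$ satisfy \eqref{eq:H}, with $R$ larger than an absolute constant. Let $a:S\X\to[0,1]$ be smooth with $P(a)<\delta/8$. Fix $\beta\in(0,\beta_0]$ and $N\geq1$, and let $\eps=C\log(RN)/R$ be as in Proposition~\ref{prop:collisions}. Suppose that
\begin{equation}\label{eq:threshold}
\#\mathcal S\geq\frac{20N\eps+220/\beta}{\delta}.
\end{equation}
Then, for a sufficiently small parameter ball $\mathbb B$ around $\X$,
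\[
\int_{\mathbb B}\|U_{\mathcal S}\|_{\mathrm{HS}}^2\,db\lesssim T^{-4}.
\]
In particular, for almost every $b\in\mathbb B$, we have $\|U_{\mathcal S}\|\to0$ as $T\to\infty$ through the values $\sqrt n$, $n\in\N$.
\end{thm}

\begin{proof}
The last statement follows from the first, since $\sum n^{-2}<\infty$. We work on the fixed manifold with the metrics $\mathsf g_b$. We replace $db$ by a smooth non-negative weight supported in a slightly larger ball, on which \eqref{eq:H} and Lemma~\ref{lem:count} still hold.

For $p,p'$ in a fundamental domain, the kernel of $U_{\mathcal S}$ is
\begin{equation}\label{eq:kernel}
U_{\mathcal S}(p,p')=\sum_{\gamma\in\Gamma}\int\prod_{i=1}^N\mathsf k(d_b(z_{i-1},z_i))\,\chi_i(\xi(z_{i-1},z_i))\,dz_1\cdots dz_{N-1},
\end{equation}
where $z_0=p$ and $z_N=\gamma p'$. Its phase is $-T\Psi$, with $\Psi=\sum_id_b(z_{i-1},z_i)$. The number of terms and the volume of the domain of integration are bounded by a fixed power of $T$.

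\emph{Step 1: straightening the paths.} The gradient of $\Psi$ in $z_i$ is comparable to the exterior angle of the path at $z_i$. Put $\eta=1/(4N)$. Insert smooth cutoffs to $|\nabla_{z_i}\Psi|\leq T^{-1/2+\eta}$ for $0<i<N$.

Where one of these cutoffs is not $1$, integrate by parts in the corresponding variable $z_i$. Derivatives of the cutoffs cost $T^{1/2-\eta}$, and derivatives of $\chi$ cost $e^L\leq T^{1/2-\eta}$. So each integration gains $T^{-2\eta}$, and the cutoffs change \eqref{eq:kernel} by $O(T^{-\infty})$.

The remaining paths have long segments and exterior angles $O(T^{-1/2+\eta})$. They therefore stay $O(T^{-1/2+\eta})$-close, in position and direction, to the geodesic from $p$ to $\gamma p'$. Moreover $z_i$ is at distance $iL+O(1)$ from $p$. This has three consequences.

First, only admissible $\gamma$ contribute, for a suitable $C_1$ in Definition~\ref{def:adm}.

Second, each $z_i$ ranges over a set of area $O(T^{-1/2+\eta})$, and $|\mathsf k|\lesssim T^{1/2}e^{-L/2}$. So the integral of the absolute value of the term belonging to $\gamma$ is
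\begin{equation}\label{eq:abs}
\lesssim T^{N/2}e^{-NL/2}\,T^{(N-1)(-1/2+\eta)}\leq Te^{-N\ell}.
\end{equation}

Third, $\partial_vd_b(z,z')$ is the integral of $\frac12\partial_v\mathsf g_b$ along the segment from $z$ to $z'$. Hence
\begin{equation}\label{eq:grad}
\nabla_b\Psi=\nabla_b\,d_b(p,\gamma p')+O(LT^{-1/2+\eta}).
\end{equation}
The error is $o(e^{-\ell})$ if $\beta_0<\frac14$.

\emph{Step 2: averaging over the surface.} Expand $|U_{\mathcal S}(p,p')|^2$ as an integral over pairs of paths, with phase $T(\Psi'-\Psi)$. Fix the two paths and integrate in $b$.

Consider $d_b(z,z')$, its gradients in $z$ and $z'$, and $\chi(\xi(z,z'))$, where $1\leq d_b(z,z')\leq L+1$. Their $b$-derivatives of order $j$ are $O(e^{CjL})$ with an absolute $C$. This follows by differentiating the geodesic equation, because the linearized flow grows like $e^{|t|}$ for every $b$ and the exponential map is expanding. Each $b$-derivative of the amplitude, including the cutoffs of Step~1, therefore costs at most $T^{1/2}e^{CL}$.

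Insert a smooth cutoff to $|\nabla_b(\Psi-\Psi')|\leq2e^{-\ell}$ which equals $1$ where this gradient is at most $e^{-\ell}$. On the complementary part, each integration by parts in $b$ gains at least $T^{-1/2}e^{CL}$. This is at most $T^{-1/4}$ if $\beta_0$ is small, so that part contributes $O(T^{-\infty})$.

In the remaining part we take absolute values. By \eqref{eq:grad}, the pair $(\gamma,\gamma')$ satisfies \eqref{eq:collision} at the parameter $b$. Proposition~\ref{prop:collisions}, which is uniform in $b$, $p$ and $p'$, and \eqref{eq:abs} now give
\[
\int|U_{\mathcal S}(p,p')|^2\,db\lesssim T^2\exp\Big(\ell\big(16+2N\eps-\tfrac{\delta}{10}\#\mathcal S\big)\Big)+O(T^{-\infty}).
\]
By \eqref{eq:threshold} and $\ell=\beta\log T$, this is $\lesssim T^{2+16-22}=T^{-4}$. Integrating in $p$ and $p'$ finishes the proof.
\end{proof}

\subsection{Proof of main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
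Put $\delta=C_2R^{-1/4}$, where the absolute constant $C_2$ is chosen at the end. We may assume $\delta<1$, so that $R$ is large. Put
\[
s_0=\lceil32/\delta^2\rceil+1,\qquad N=\Big\lceil\frac{2000\cdot4^{s_0}}{\beta_0\delta^2}\Big\rceil,\qquad \beta_s=4^{-s}\beta_0\quad(0\leq s\leq s_0).
\]
Fix a countable uniformly dense family of smooth functions $a$ with values in $[0,1]$. For each $a$, the surfaces satisfying \eqref{eq:H} and $P(a)<\delta/8$ are covered by countably many balls as in Theorem~\ref{thm:precise}. So, outside a null set of surfaces, the last conclusion of that theorem holds for all these $a$, all $\beta_s$ and all $\mathcal S$ satisfying \eqref{eq:threshold}.

Let $\X$ be such a surface. Suppose that eigenfunctions $\phi_j$ have a quantum limit $\mu$ with $h(\mu)<1-\delta$. Choose $a$ in our family by Lemma~\ref{lem:potential}. Choose $T=T_j$ of the form $\sqrt n$ with $|T-r_j|\leq1/T$, and let $\nu_j$ be given by (Q3). Then $\nu_j\to\mu$.

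\emph{Step 1: choice of the time scale.} Let $A^{(s)}$ be the average of $a\circ\varphi_t$ over $[0,2\beta_s\log T]$. It is the mean of four time translates $A^{(s+1)}_1,\dots,A^{(s+1)}_4$ of $A^{(s+1)}$. If $\beta_0$ is small, (Q3) shows that these translations change the $\nu_j$-integrals of the averages and of their squares by $o(1)$. Hence $\nu_j(A^{(s+1)}_i)\to\int a\,d\mu>\delta$, and
\[
\frac14\sum_{i=1}^4\nu_j\big((A^{(s+1)}_i-A^{(s)})^2\big)=\nu_j\big((A^{(s+1)})^2\big)-\nu_j\big((A^{(s)})^2\big)+o(1).
\]
The right-hand sides, summed over $s<s_0$, are at most $1+o(1)$. After passing to a subsequence, there is therefore an $s<s_0$ for which this quantity is at most $1/s_0+o(1)$.

Take $\beta=\beta_s$, so that $A_-=A_1^{(s+1)}$ and $A_+=A_4^{(s+1)}$. For large $j$ we have $\nu_j((A_--A_+)^2)\leq8/s_0+o(1)\leq\delta^2/4$, and so
\[
\nu_j\big(\min(A_-,A_+)\big)=\tfrac12\nu_j(A_-+A_+)-\tfrac12\nu_j(|A_--A_+|)\geq\tfrac34\delta .
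\]
Since $0\leq A_\pm\leq1$, the set where $\min(A_-,A_+)\geq\delta/2$ has $\nu_j$-measure at least $\delta/4$. On this set $\chi=1$. By (Q3) and Lemma~\ref{lem:onestep}, along a further subsequence,
\begin{equation}\label{eq:weight}
\langle U_\chi\phi_j,\phi_j\rangle\longrightarrow w_0\geq\delta/4 .
\end{equation}

\emph{Step 2: Bernstein's inequality.} Consider the polynomials
\[
f_j(w)=\big\langle\big(U_1+(w-1)U_\chi\big)^N\phi_j,\phi_j\big\rangle=\sum_{\mathcal S}(w-1)^{\#\mathcal S}\langle U_{\mathcal S}\phi_j,\phi_j\rangle .
\]
By (Q1) and Lemma~\ref{lem:onestep}, the operator $U_1+(w-1)U_\chi$ is within $o(1)$ of $(1-A+wA)U_1$, where $0\leq A\leq1$. For $|w|=1$, the factor $1-A+wA$ is a contraction. So a subsequence of $f_j$ converges to a polynomial $f$ with $|f|\leq1$ on the unit circle. By Lemma~\ref{lem:onestep} and \eqref{eq:weight}, $f'(1)=Nw_0$.

By Theorem~\ref{thm:precise}, the terms satisfying \eqref{eq:threshold} vanish in the limit. So the degree of $f$ is at most the right-hand side of \eqref{eq:threshold}. Bernstein's inequality $|f'(1)|\leq\deg f$ gives
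\[
\frac{\delta^2}{4}\leq20\eps+\frac{220}{\beta N}\leq20\eps+\frac{\delta^2}{8}.
\]
Since $\log N\leq C\delta^{-2}$, we obtain $\delta^2\leq C(\log R+\delta^{-2})/R$. In other words, $C_2^2\leq C(R^{-1/2}\log R+C_2^{-2})$. This is false if $C_2$ is a large enough absolute constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:WP}]
Put $R=\frac13\log g$. By Mirzakhani \cite[\S4]{Mi13}, with probability tending to $1$ the systole exceeds $1/R$ and $\lambda_1\geq c$, for an absolute constant $c>0$.

Monk and Thomas \cite{MT22} show that for each fixed $c'<1$, a random surface is $(c'\log g)$-tangle-free with probability tending to $1$. They also show that on an $L'$-tangle-free surface, the elements of $\Gamma$ moving a given point by less than $L'/2$ generate a cyclic group. Taking $c'=0.9$, we see that \eqref{eq:H} holds with probability tending to $1$.

The Weil--Petersson measure has a smooth density, so Theorem~\ref{thm:main} gives the entropy bound. Every sequence of eigenfunctions with $r_j\to\infty$ has a subsequence with a quantum limit. The second assertion therefore follows from Proposition~\ref{prop:equi} with $\delta=C(\log g)^{-1/4}$.
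\end{proof}

\end{document}
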